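\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\sM}{\overline{\mathcal M}}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sN}{\mathcal N}
\newcommand{\sW}{\mathcal W}
\newcommand{\tM}{\widetilde M}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title{Inseparable rulings of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Over $\mathbb C$, Harris and Mumford \cite{HM} disproved Severi's conjecture
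that the moduli space $M_g$ is unirational, by showing that it can be of
general type. In characteristic $p$ that is no obstruction. A variety of general
type can be dominated by a projective space \cite{Sh}, and the map can even be
purely inseparable, as it is for the Zariski surfaces $z^p=f(x,y)$. Sawin
\cite{Sa} has asked whether Severi's conjecture holds in characteristic $p$,
and whether $M_g$ can be uniruled there for infinitely many $g$.

Fix an algebraically closed field $k$ of characteristic $p$ and put $F=k(M_g)$.
A \emph{ruling} of $M_g$ will mean a finite extension $K$ of $F$ of the form
$K=k_0(t)$, where $k\subset k_0$ and $t$ is transcendental over $k_0$.
So $M_g$ is uniruled if and only if it has a ruling.
The first result disposes of the purely inseparable case, and somewhat more.

\begin{theorem}\label{main1}
There is an integer $g_0$ such that, if $g\ge g_0$ and $p>2g+1$, then no ruling
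of $M_g$ is a normal extension of $F$. In particular, $M_g$ is not purely
inseparably uniruled or unirational.
\end{theorem}

That is, $M_g$ cannot be obtained from a ruled variety by dividing by a finite
group and then applying a purely inseparable map of any degree.
This is a special case of a statement about arbitrary rulings.

\begin{theorem}\label{main2}
There are absolute constants $g_0$ and $c>0$ with the following property.
Suppose that $g\ge g_0$, that $p>2g+1$ and that $K$ is a ruling of $M_g$.

\noindent $(1)$ The subfield $K$ of $\overline F$ has at least $c\log g$
conjugates over $F$. So the separable degree of $K/F$ is at least $c\log g$.

\noindent $(2)$ The inseparable degree of $K/F$ is at least
$p^{\,3g-3-g/(c\log g)}$.
\end{theorem}

These results fall short of a full answer to Sawin's questions. I cannot
exclude non-normal rulings for which both degrees are large, and nothing is
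proved when $p\le 2g+1$. On the other hand, I know of no earlier result that
excludes purely inseparable rulings of $M_g$, of unbounded degree, for even
one pair $(g,p)$.

The closest earlier work is that of Sawin, who shows that $M_{1,n}$ is not
uniruled when $n\ge p\ge 11$. He uses ordinary cusp forms to control the
Frobenius eigenvalues on its cohomology, and observes that the corresponding
information about $M_g$ is lacking. Over $\mathbb C$, Farkas \cite{F} has
recently bounded from below the genus of a curve through a general point of
$M_g$. That argument needs the normal bundle of a moving curve to be generically
generated by its sections, which fails for an inseparable family.

The proof here uses only those vector fields that come from the ruling. Its
main input is the theorem of Bakker and Grushevsky \cite{BG} that the slope of
$\overline M_g$ is $O(1/\log^2g)$, which implies that a family through the
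generic curve has few nodes relative to its degree. A rational curve in the
coarse moduli space can also have fibres that are not semistable, and most of
the work goes into bounding those. This is done by a count of sections in the
manner of Tai \cite{T} and of \cite{BG}. The idea that a curve meets orbifold
loci rarely, relative to its degree, appears in the work of Bakker and
Tsimerman \cite{BT} on products of modular curves. After that, Bogomolov
instability, used in characteristic $p$ as in \cite{Sz} and \cite{SB},
produces a divisor of small degree on the generic curve. The Franchetta theorem
\cite{Sc} restricts such divisors.

\section{Stable curves with an automorphism}\label{aut}

From now on $g$ is large and $p>2g+1$. The letter $C$ denotes a positive
absolute constant, which can change from line to line. Write $\sM=\sM_g$ for
the stack of stable curves over $k$ and $\delta$ for its boundary.
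For a stable pointed family $f:(\mathcal X,P)\to S$ put
$\kappa=f_*((\omega+P)^2)$. The class $\omega+P$ is nef, the cotangent classes
$\psi_i$ are nef, and $\kappa$ is ample on $\sM_{h,n}$
(see \cite{Ko}, \cite{Co}). On $\sM$ we have $\kappa=12\lambda-\delta$.

If $l\ge3$ is a prime that is a primitive root modulo $p$, then the order of
$GL_{2g}(\mathbb F_l)$ is prime to $p$. By considering the $l$-torsion of
Jacobians (\cite{DM}, 1.13 and 2.4), it follows that automorphism groups of
stable curves of genus $g$ have order prime to $p$, and that stable reduction
is always attained over a Galois extension of degree prime to $p$.

Suppose that $\sigma$ is an automorphism of a stable curve $X$ of genus $g$.
Group the components of the normalization of $X$ into $\sigma$-orbits $X_v$.
Let $P_v\subset X_v$ be the inverse image of the nodes, put
$\gamma_v=\deg\omega_{X_v}(P_v)$ and let $M_v$ be the order of $\sigma$ on $X_v$.
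Call $v$, or a component of $X_v$, \emph{moved} if $M_v>1$ and \emph{fixed}
otherwise, and put
$$\gamma=\gamma(X,\sigma)=\sum_{v\ \mathrm{moved}}\gamma_v .$$
This is positive if $\sigma\ne1$. By tameness it is locally constant in families.

The quotient $Y_v=X_v/\sigma$ is a connected curve, of genus $h_v$, say. Mark on
it the branch points and the image of $P_v$, and let $n_v$ be the number of
marked points. An orbit of nodes either \emph{pairs} two distinct marked
points, or has all its branches over one marked point; in the second case call
that point \emph{folded}. For $v$ moved, let $a_v$ be the number of marked
points of $Y_v$ that are paired with a point on a fixed component, and $b_v$ the
number of its other paired points.

\begin{lemma}\label{hurwitz} Suppose that $v$ is moved.

\noindent $(1)$ $M_v(1+h_v+n_v)\le C\gamma_v$.

\noindent $(2)$ $2h_v+a_v+\frac12b_v-1\le\frac34\gamma_v$.
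\end{lemma}

\begin{proof}
By Riemann--Hurwitz, $\gamma_v/M_v=2h_v-2+\sum_y\alpha_y$, summed over the marked
points. Here $\alpha_y=1$ if $y$ lies under $P_v$, and otherwise
$\alpha_y=1-1/e_y\ge\frac12$, where $e_y$ is the ramification index. A positive
number of this form is at least $1/42$, and (1) follows.

For (2), put $z=2h_v-2+a_v+b_v$. Then $\gamma_v\ge\max(1,2z)$ and the left side
of (2) is $z+1-\frac12b_v$. This suffices unless $b_v=0$ and $z\in\{0,1\}$.
In that case, note that each point counted by $a_v$ has a single preimage,
while a folded point has an even number of them. So
$\gamma_v\equiv a_v\equiv z\pmod2$, whence $\gamma_v\ge z+2$, which is enough.
\end{proof}

A \emph{sector} is a connected component $Z$ of the stack of pairs $(X,\sigma)$
with $\sigma\ne1$. It is smooth, and $Z\to\sM$ is finite and unramified. Fix an
embedding $\zeta:\Z_{(p)}/\Z\to k^*$, and say that an eigenvector of $\sigma$
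with eigenvalue $\zeta(w)$, where $0\le w<1$, has \emph{weight} $w$.
The conormal bundle $\sN$ of $Z\to\sM$ is the part of $\Omega^1_{\sM}|_Z$ of
non-zero weight.

For the rest of this section $(X,\sigma)$ is the geometric generic point of a
sector $Z$. There is an exact sequence
\begin{equation}\label{cot}
0\to\bigoplus_{\mathrm{nodes}}L_+\otimes L_-\to\Omega^1_{\sM}|_X\to
\bigoplus_vH^0(X_v,\omega^{2}(P_v))\to0,
\end{equation}
where $L_\pm$ are the cotangent lines to the two branches of a node. The nodes of
$X$ persist along $Z$, so the first term lies in $\sN$. In particular, every
node has a moved branch. Suppose that $\epsilon$ is an orbit of $l_\epsilon$
nodes, whose branches lie on $X_{v_\pm}$ and have ramification indices $e_\pm$
over $Y_{v_\pm}$. Put $M_\epsilon=M_{v_+}+M_{v_-}$. Then, by \ref{hurwitz},
\begin{equation}\label{edges}
l_\epsilon e_\pm\le M_\epsilon\qquad\text{and}\qquad
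\sum_\epsilon M_\epsilon\le C\gamma .
\end{equation}
It follows that the number of fixed components, and the total number of marked
points, are at most $C\gamma$.

\begin{lemma}\label{weights}
The weights of $\sN$ that come from $v$ are at least $1/M_v$, and those that
come from $\epsilon$ are at least $1/(l_\epsilon e_+e_-)$. The rank of $\sN$ is
at most $C\gamma$, and the product of its weights is at least $C^{-\gamma}$.
\end{lemma}

\begin{proof}
The weights from $v$ are multiples of $1/M_v$. Each eigenspace is the space of
sections of a line bundle on $Y_v$ of degree at most $2\gamma_v/M_v$, so has
dimension at most $C\gamma_v/M_v$. Since $M!/M^M\ge e^{-M}$, the product of these
weights is at least $C^{-\gamma_v}$.

Put $l=l_\epsilon$. Then $\sigma^l$ acts on $L_+\otimes L_-$ by a root of unity
$\zeta(w)\ne1$ whose order divides $e_+e_-$. (If $\sigma^l$ exchanges the
branches, then this is the scalar by which $\sigma^{2l}$ acts on $L_+$.) The
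weights from $\epsilon$ are $(w+j)/l$ for $0\le j<l$, and their product is at
least $(l-1)!/(e_+e_-l^l)\ge C^{-M_\epsilon}$. Now use (\ref{edges}).
\end{proof}

Next we bound the total size of the sectors. Let
$$V_{h,n}=\frac{(2\pi^2)^{d}}{d!}\int_{\sM_{h,n}}\kappa^{d},\qquad d=3h-3+n,$$
be the Weil--Petersson volume. Such intersection numbers do not depend on the
characteristic. Mirzakhani (\cite{Mi}, Lemma 3.2) shows that
$V_{h-1,n+4}\le V_{h,n+2}$ and that, for all $t_i\ge0$,
\begin{equation}\label{psi}
\int_{\sM_{h,n}}\Big(\kappa+\sum t_i\psi_i\Big)^{d}\le
\exp\Big(\pi\sum\sqrt{t_i}\Big)\int_{\sM_{h,n}}\kappa^{d}.
\end{equation}
Mirzakhani and Zograf \cite{MZ} show that, for fixed $n$, the volume $V_{h,n}$ is
asymptotic to a positive constant times $(2h-3+n)!\,(4\pi^2)^{2h-3+n}/\sqrt h$.
The first inequality reduces any $n$ to $n\le3$, so that, uniformly in $(h,n)$,
\begin{equation}\label{vol}
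V_{h,n}\le C(2h-3+n)!\,(4\pi^2)^{2h-2+n},\qquad
V_{g,0}\ge\frac{(2g-3)!\,(4\pi^2)^{2g}}{C\sqrt g}.
\end{equation}

Suppose that $X$ has $r$ moved orbits and $r'$ fixed components. Ordering
these, and ordering the marked points on each $Y_v$, gives an \'etale cover $Z'$
of a dense open substack of $Z$, of degree $r!\,r'!\prod n_v!$. Since tame covers
deform uniquely, $Z'\to\prod_v\sM_{h_v,n_v}$ is generically \'etale. Let
$\rho(Z)$ be its degree divided by $r!\,r'!\prod n_v!$, and put
$$V(Z)=\rho(Z)\prod_vV_{h_v,n_v}.$$

\begin{proposition}\label{count}
The sum of $V(Z)$ over all sectors with a given value of $\gamma$ is at most
$C^\gamma g^{\frac12-\lceil\gamma/5\rceil}V_{g,0}$.
\end{proposition}

\begin{proof}
By \ref{hurwitz} and (\ref{edges}), there are at most $C^\gamma$ choices for the
following data: $r$ and $r'$; all the $n_v$; $h_v$ and $M_v$ for $v$ moved; and
the sets of paired and of folded points. Fix these, and suppose that $2E$ points
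are paired.

To recover $(X,\sigma)$ from the pointed curves $Y_v$ we must choose three things.
The first is a $\Z/M_v$-torsor over each punctured $Y_v$, and there are at most
$\prod M_v^{2h_v+n_v}\le C^\gamma$ choices. The second is the pairing, with at
most $2^EE!$ choices. The third is an equivariant bijection between the fibres
over each pair, with at most $\prod M_\epsilon\le C^\gamma$ choices. So the
sum to be estimated is at most $C^\gamma$ times the largest value of
$$\frac{E!}{r!}\prod_{v\ \mathrm{moved}}\frac{V_{h_v,n_v}}{n_v!}\ \cdot\
\sum\prod_{v\ \mathrm{fixed}}V_{h_v,n_v},$$
where the last sum is over the genera of the fixed components.

The numbers $2h_v-3+n_v$, for $v$ fixed, add up to $2g-2-\gamma-r'$. Since
$\sum_{i+j=s}i!\,j!\le3\,s!$, it follows from (\ref{vol}) that the last sum is at most
$$C^\gamma(4\pi^2)^{2g}(2g-2-\gamma-r')!\,.$$
For $v$ moved, (\ref{vol}) gives $V_{h_v,n_v}/n_v!\le C^{\gamma_v}(2h_v)!$.
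Also $E=\sum(a_v+\frac12b_v)$, so that
$E+\sum2h_v\le r+\lfloor3\gamma/4\rfloor$ by \ref{hurwitz}; both sums are over
the moved $v$. Hence
$$\frac{E!}{r!}\prod_{v\ \mathrm{moved}}(2h_v)!\le
\frac{(r+\lfloor3\gamma/4\rfloor)!}{r!}\le C^\gamma\lfloor3\gamma/4\rfloor!\,.$$
The total is therefore at most
$C^\gamma(4\pi^2)^{2g}(2g-2-r'-\lceil\gamma/4\rceil)!$.
If $r'=0$, then $\gamma=2g-2$ is large. So in every case the factorial is at most
$(G-j)!$, where $G=2g-3$ and $j=\lceil\gamma/5\rceil$. Finally,
$(G-j)!\le G!\,(e/G)^j$, and the result follows from (\ref{vol}).
\end{proof}

\section{Bad fibres are rare}\label{rare}

Suppose that $R$ is a strictly henselian discrete valuation ring containing $k$,
with uniformizer $\pi$, and that $X$ is a smooth curve of genus $g$ over its
fraction field. Then $X$ has a stable model over $R'=R[s]$, where $s^N=\pi$ and
$N$ is prime to $p$. Normalize $\ord$ so that $\ord\pi=1$. The automorphism
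$s\mapsto\zeta(1/N)s$ acts on the stable model and induces an automorphism
$\sigma$ of the geometric closed fibre $X_0$. Put $\gamma(X)=\gamma(X_0,\sigma)$.
A node with local equation $xy=q$ has \emph{thickness} $\ord q$; let $\delta(X)$
be the sum of the thicknesses. These numbers do not depend on $N$.

\begin{theorem}\label{vanish}
There is an absolute constant $c_1>0$ such that the following holds with
$T=\lfloor c_1\log^2g\rfloor$. For some $m>0$ there are non-zero sections
$f_1,f_2$ of $m\kappa$ on $\sM$ such that, for all $R$ and $X$,
$$\ord f_1(X)\ge mT\delta(X)\qquad\text{and}\qquad\ord f_2(X)\ge mT\gamma(X).$$
\end{theorem}

The existence of $f_1$ is due to Bakker and Grushevsky. Here is an outline of
the construction of $f_2$.

\noindent (1) The Galois action forces a local co-ordinate of weight $w$ on
$\sM$ to have order at least $w$ at $X$. So it is enough for $f_2$ to vanish to
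weighted order $mT\gamma$ along each sector.

\noindent (2) The number of conditions that this imposes along $Z$ is bounded,
up to a factor $\exp(C\gamma\sqrt T)$, by the volume $V(Z)$.

\noindent (3) By \ref{count}, all the sectors together impose fewer conditions
than there are sections.

Step (2) needs a simple form of the Le Potier--Simpson estimate
(compare \cite{HL}, 3.3). Fix a projective variety $V$ of dimension $d$ and a
dense open subset $V^0$. For a vector bundle $\sW$ and a $\Q$-divisor class $H$,
write $\sW\preceq H$ if, for every smooth projective curve $\Gamma\to V$ that
meets $V^0$, every line sub-bundle of $\sW|_\Gamma$ has degree at most
$H.\Gamma$. This says that the $\Q$-twist of $\sW^\vee$ by $H$ is nef on each
such $\Gamma$. So these bounds are additive under tensor products and symmetric
powers, in any characteristic \cite{Ba}.

\begin{lemma}\label{lps}
Suppose that $H$ is nef, that $A$ is a line bundle and that $\sW_m\preceq mH$.
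Then $h^0(V,\sW_m\otimes A)\le\rk\sW_m\cdot(H^d/d!+o(1))m^d$ as $m\to\infty$.
\end{lemma}

\begin{proof}
After approximating $H$ from above by an ample class, it is enough to show
that if $H_0$ is very ample and $\sW\preceq\mu H_0$, with $\mu\ge0$ an integer, then
$$h^0(\sW)\le\rk\sW\cdot H_0^d\binom{\mu+d}{d}.$$
We prove this for all reduced equidimensional $V$, by induction on $d$; it is
trivial for $d=0$. Restriction to general curves shows that $\sW(-(\mu+1)H_0)$
has no sections. So if $V_1\in|H_0|$ is general, then
$h^0(\sW)\le\sum_{j=0}^{\mu}h^0(V_1,\sW(-jH_0))$, and the induction hypothesis
gives the result.
\end{proof}

By \cite{KV} there is a finite flat surjection $\tM\to\sM$, of degree $\Delta$,
say, from a smooth projective variety. Put $n=3g-3$ and
$\tZ=Z\times_{\sM}\tM$. Let $\mathcal S_m$ be the summand of
$\Sym^\bullet\sN$ spanned by the monomials in eigenvectors whose weights add up
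to less than $mT\gamma$.

\begin{proposition}\label{conditions}
For every $T\ge1$ and every sector $Z$,
$$\limsup_{m\to\infty}\ m^{-n}h^0(\tZ,\mathcal S_m(m\kappa))\le
\Delta\,(2\pi^2)^{-n}\exp(C\gamma\sqrt T)\,V(Z).$$
\end{proposition}

\begin{proof}
Put $d=\dim Z$. The rank of $\mathcal S_m$ is asymptotic to
$(mT\gamma)^{n-d}/((n-d)!\prod w)$, the product being over the weights of $\sN$.
By \ref{weights} this is at most $\exp(C\gamma\sqrt T)m^{n-d}$.

Since $\tZ$ is finite and flat over $Z$, the sheaf $\sO_{\tZ}$ is filtered by
torsion-free sheaves on the reduced components of $\tZ$, and each of these
embeds in a sum of line bundles of the same rank. Moreover, if $\nu$ is an
alteration of degree $e$ of such a component, then $\nu_*\sO$ contains $e$ copies
of some line bundle. So, at the cost of a twist by a fixed line bundle, we can
count sections on an alteration $V$ and then divide by its degree over $Z$.
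Choose $V$ so that the components, the branches at the nodes and the
ramification points are all labelled, and so that each $X_v\to Y_v$ extends to a
cover of stable pointed families when the ramification points are marked. Let
$V^0$ be the locus where these families are smooth.

Write $\kappa_v$ for the $\kappa$-class of $(X_v,P_v)$, so that
$\kappa=\sum\kappa_v$. Write $\kappa'_v$ and $\psi'$ for the classes pulled back
from $\sM_{h_v,n_v}$. The cover is log \'etale when the ramification points are
marked, and forgetting a point can only decrease $\kappa$ and $\psi$. So, on
curves that meet $V^0$,
$$\kappa_v\le M_v\kappa_v'\qquad\text{and}\qquad L_\pm\le\psi'_\pm/e_\pm.$$
Also, $f_*\omega^2_{X_v}(P_v)\preceq2\kappa_v/\gamma_v$. Indeed, a line sub-bundle
$L$ over a curve gives an effective divisor in the class $2\omega+P-f^*L$ on one
of the (isomorphic) components of the family. Intersect it with the nef class
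$\omega+P$ and use $(\omega+P).P=0$.

The sequence (\ref{cot}) filters the pullback of $\mathcal S_m$ by tensor
products of symmetric powers of the eigenbundles attached to the moved $v$ and
to the $\epsilon$. For one such product, let $x_v$ and $x_\epsilon$ be the total
weights contributed by $v$ and by $\epsilon$, divided by $m$ and rounded up to
integers. Then $\sum x_v+\sum x_\epsilon\le CT\gamma$, so that only finitely many
vectors $x$ occur. By \ref{weights}, the corresponding total degrees are at most
$mx_vM_v$ and $mx_\epsilon l_\epsilon e_+e_-$. So, by (\ref{edges}), this
product, twisted by $m\kappa$, is $\preceq mH_x$, where $H_x$ is the nef class
$$H_x=\sum_vA_v\kappa_v'+
\sum_\epsilon x_\epsilon M_\epsilon(\psi'_{\epsilon,+}+\psi'_{\epsilon,-}).$$
Here $A_v=1$ if $v$ is fixed and $A_v=M_v(1+2x_vM_v/\gamma_v)$ if $v$ is moved.

For $v$ moved, $d_v=3h_v-3+n_v$ is at most $C\gamma_v/M_v$. Since
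$\log(1+y)\le\sqrt y$, it follows that
$d_v\log A_v\le C\gamma_v+C\sqrt{x_v\gamma_v}$. By Cauchy--Schwarz, both
$\sum\sqrt{x_v\gamma_v}$ and $\sum\sqrt{x_\epsilon M_\epsilon}$ are at most
$C\gamma\sqrt T$. So (\ref{psi}), applied to each factor of
$\prod\sM_{h_v,n_v}$, gives
$$\frac{1}{\deg(V/Z)}\cdot\frac{H_x^d}{d!}\le
\exp(C\gamma\sqrt T)\,(2\pi^2)^{-d}\,V(Z).$$
Since $n-d\le C\gamma$, the proposition follows from \ref{lps}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
According to Theorem 1.1 of \cite{BG}, over $\mathbb C$ the class
$a\lambda-\delta$ is effective for some $a\le C/\log^2g$. So, if $c_1$ is small,
some multiple of $\kappa-T\delta$ has a non-zero section over $\Q$. Since $\sM_g$
is smooth over $\Z$ with geometrically irreducible fibres, this section can be
scaled to have non-zero reduction modulo $p$. This gives $f_1$.

Near a point $(X_0,\sigma)$ of a sector $Z$, let $I_a$ be the ideal, in the strict
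henselization of $\sM$, generated by the products of eigenfunctions of $\sigma$
whose weights add up to at least $a$. In co-ordinates that diagonalize $\sigma$
it is generated by the monomials of total weight at least $a$. These ideals
define a filtration on the formal neighbourhood of $Z\to\sM$ whose graded algebra
is $\Sym^\bullet\sN$. So the requirement that a section of $m\kappa$ on $\tM$
should lie in $I_{mT\gamma}\sO_{\tM}$ along $\tZ$ imposes at most
$h^0(\tZ,\mathcal S_m(m\kappa))$ linear conditions.

Now $h^0(\tM,m\kappa)\sim\Delta(2\pi^2)^{-n}V_{g,0}m^n$. By \ref{count} and
\ref{conditions}, the ratio to this of the number of conditions imposed by all
sectors is asymptotically at most
$$\sum_{\gamma\ge1}\exp(C\gamma\sqrt T)\,g^{\frac12-\lceil\gamma/5\rceil}.$$
Choose $c_1$ so that $\exp(C\sqrt T)\le g^{1/20}$. Then the sum is at most
$5\sqrt g\sum_{j\ge1}g^{-3j/4}$, which is less than $1$. So for $m$ large there is a
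non-zero section $\tilde f$ that satisfies all the conditions.

Given $R$ and $X$, the map from $\operatorname{Spec}R'$ to the deformation space
of $X_0$ is equivariant. So an eigenfunction of weight $w$ pulls back to an
eigenvector in $R'$, which has order at least $w$. Hence $\tilde f$ is divisible by
$\pi^{mT\gamma(X)}$ on the finite flat $R'$-scheme
$\tM\times_{\sM}\operatorname{Spec}R'$. Take $f_2$ to be the norm of $\tilde f$,
and raise $f_1$ and $f_2$ to powers so that their degrees agree.
\end{proof}

\section{Kodaira--Spencer classes have small support}\label{KS}

In this section $K=k_0(t)$ is a ruling, $B=\PP^1_{k_0}$ and $X$ is the pullback
to $K$ of the generic curve. Fix a $k$-derivation $\partial$ of $K$ that
preserves every local ring of $B$, and let $\xi\in H^1(X,T_X)$ be its
Kodaira--Spencer class. Say that a class in $H^1(T_X)$ is \emph{supported} on an
effective divisor $D$ if it maps to zero in $H^1(T_X(D))$.

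\begin{theorem}\label{support}
$\xi$ is supported on a divisor on $X_{\overline K}$ of degree at most
$Cg/\log g$.
\end{theorem}

We first construct a surface. Choose $t$ so that $X$ has good reduction at
infinity. Take a sufficiently divisible even $N$ that is prime to $p$, and a
square-free polynomial $\phi\in k_0[t]$, of degree divisible by $N$, that
vanishes at every place of bad reduction. Let $B_1\to B$ be the regular curve
defined by $s^N=\phi$. Then $X$ has a stable model over $B_1$. Let $f:S\to B_1$
be its minimal resolution and put $\omega=\omega_{S/B_1}$. Intersection numbers
on $S$ are taken over $k_0$ and \emph{divided by $N$}. The class $\omega$ is nef,
and $\omega^2>0$ because the moduli map is not constant.

For a closed point $b$ of $B$, let $\gamma_b$ and $\delta_b$ be the invariants of
Section \ref{rare}. Since $X$ is the generic curve, $f_1$ and $f_2$ do not vanish
on it. Therefore
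\begin{equation}\label{few}
\sum_b\deg(b)(\gamma_b+\delta_b)\le2\omega^2/T.
\end{equation}

Consider the geometric stable fibre over a zero of $\phi$, with its automorphism
$\sigma$. If a node has a fixed branch, then its smoothing parameter is an
eigenfunction of $\sigma$, and its thickness $\ell$ is congruent to the weight
modulo $1$. So $\ell\in\Z$ if both branches are fixed, and $\ell\ge1/M_v$ if the
other branch lies on a moved $X_v$. In $S$ the node is replaced by a chain; index
the chain and the two branches by $x\in\frac1N\Z\cap[0,\ell]$. Define a function
$u$ on the components of the fibre of $S$ as follows:
\begin{itemize}
\item $u=1$ on moved components and on chains that join two of them;
\item $u=0$ on fixed components;
\item $u=\max(0,1-M_vx)$ on a chain from a moved $X_v$, at $x=0$, to a fixed
component;
\item $u=\max(0,1-2|x-\ell/2|)$ on a chain that joins two fixed branches.
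\end{itemize}
Let $U$ be the effective vertical divisor on $S$ whose multiplicities are $Nu$.
These are integers, and $U$ is Galois invariant. Put
$\eta=\frac12\omega.U-\frac14U^2$.

\begin{lemma}\label{cost} $\eta\le C\omega^2/T$.\end{lemma}

\begin{proof}
Apart from the factor $\deg(b)$, the fibre over $b$ contributes $\gamma_b$ to
$\omega.U$. Each chain of the third kind contributes at most $M_v$ to $-U^2$, and
these add up to at most $C\gamma_b$, by \ref{hurwitz}. Each chain of the fourth
kind contributes $4$, and there are at most $\delta_b$ of them. Now use (\ref{few}).
\end{proof}

The next lemma is where we use the fact that $X$ is defined over $B$, and not
merely over $B_1$.

\begin{lemma}\label{extend}
$\xi$ extends to a class in $H^1(S,\sO(U-\omega))$.
\end{lemma}

\begin{proof}
The group in question surjects onto the sections of $R^1f_*\sO(U-\omega)$ modulo
torsion, and that sheaf is dual to $f_*\sO(2\omega-U)$. So we must show that
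$\langle\xi,\varphi\rangle$ is regular for every local section $\varphi$ of
$f_*\sO(2\omega-U)$. This is clear away from the zeroes of $\phi$. At such a zero
let $R$ be the strict henselization of $B$, with $\pi=\phi$ and $R'=R[s]$. We can
assume that $\varphi$ is an eigenvector for the Galois group, so that
$\varphi=s^j\varphi_0$ with $0\le j<N$ and $\varphi_0$ invariant. Then $\varphi_0$
has order strictly greater than $u-1$ along each component of the fibre.

So $\varphi_0$ vanishes on the moved components. On a fixed component its order is
an integer, by invariance, and so is non-negative. Hence $\varphi_0$ is regular on
the stable model. It also vanishes at every node of the closed fibre. This is
clear if the node has a moved branch. Otherwise $\varphi_0$ has positive order on
the middle component of the chain, where a local generator of $\omega^2$ has order
zero.

On $\sM$ the bundle of quadratic differentials is $\Omega^1_{\sM}(\log\delta)$, and
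residues are given by values at the nodes. So we can write
$$\varphi_0=\sum\alpha_i\frac{dq_i}{q_i}+\sum\beta_j\,dz_j,\qquad
\alpha_i\in sR',\quad\beta_j\in R',$$
where the $q_i$ are the smoothing parameters and the $z_j$ are further local
co-ordinates. The derivation $\pi\partial$ maps $R$ into $\pi R$ and takes $s$ to
$s\,\partial\pi/N$. So it maps $R'$ into $sR'$, and $\pi\partial q_i/q_i\in R'$.
Therefore $\pi\langle\xi,\varphi_0\rangle$ lies in $sR'$. Being invariant, it lies
in $\pi R$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
Put $A=\omega-U$. By \ref{cost}, $A^2=\omega^2-4\eta>0$. By \ref{extend} there is
an extension
$$0\to\sO_S\to\sE\to\sO(A)\to0$$
whose class on the generic fibre is $\xi$. For $q=p^r$ let $\sE_q$ be its pullback
by the $r$th power of the absolute Frobenius.

First, some $\sE_q$ is unstable on the generic fibre. Suppose not, and put
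$\sG=\mathcal End(\sE_q)$. Then $\sG(D)$ has no sections whenever $D$ has negative
degree on the generic fibre. Fix an effective divisor $H$ whose degree there
exceeds $2g-2$. The bundle $\sG$ is filtered by $\sO(-qA)$, $\sO$, $\sO$ and
$\sO(qA)$. So restriction to $H$ shows that $h^0(\sG)$ and
$h^2(\sG)=h^0(\sG(K_S))$ are $O(q)$. But $\chi(\sG)=Nq^2A^2+4\chi(\sO_S)$, which
is a contradiction.

Take the least such $q$. The destabilizing sub-bundle on the generic fibre extends
to a saturated line bundle in $\sE_q$. This maps non-trivially to $\sO(qA)$, so is
$\sO(qA-D)$ with $D$ effective. Write the degree of $D$ on the generic fibre as
$aq(2g-2)$, so that $0\le a<\frac12$. Since $c_2(\sE_q)=0$, we have
$D.(qA-D)\le0$. For the effective $\Q$-divisor $D_1=\frac1qD+\frac12U$ this
says that
$$\omega.D_1-D_1^2\le\eta.$$
The class $D_1-a\omega$ has degree zero on the generic fibre, so its square is not
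positive, by the index theorem. Adding these inequalities gives
$$(1-2a)\,\omega.D_1+a^2\omega^2\le\eta.$$
Since $\omega$ is nef, it follows from \ref{cost} that $a^2\le C/T$.

It remains to show that $q=1$. Otherwise, by Cartier descent and the minimality
of $q$, the destabilizing sub-bundle on $X_{\overline K}$ is not preserved by the
canonical connection. Its second fundamental form is then a non-zero map
$\sO(qA-D)\to\sO(D)\otimes\omega$ on that curve. So $q(1-2a)\le1$ and
$a\ge\frac14$, which is impossible for large $g$.

Thus $\omega(-D)$ lifts to $\sE$ on the generic fibre. That is, $\xi$ is supported
on $D$, whose degree is $a(2g-2)\le Cg/\log g$.
\end{proof}

\section{Rulings}\label{rulings}

Now let $X$ denote the generic curve over $\overline F$, so that
$H^1(X,T_X)=\Der_k(F)\otimes_F\overline F$. For a ruling $K\subset\overline F$, let
$W_K$ be the image of the restriction map
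$$\Der_k(K)\otimes_K\overline F\to H^1(X,T_X).$$
This depends only on the field $K$, and not on its presentation as $k_0(t)$.

\begin{proposition}\label{common}
There is a number $d\le Cg/\log g$, independent of $K$, such that among the divisors
of degree at most $d$ that support every element of $W_K$ there is a unique
minimal one, $D_K$.
\end{proposition}

\begin{proof}
Let $d$ be the integer part of the bound in \ref{support}. Extend the
$k$-derivations of $k_0$ to $K$ by making them kill $t$. Together with
$\partial/\partial t$ they span a $k_0$-vector space of derivations that preserve
$k_0[t]$ and $k_0[1/t]$, and so every local ring of $B$. The image of this space is
Zariski dense in $W_K$. The classes supported on some divisor of degree $d$ form a
closed set. So, by \ref{support}, every element of $W_K$ is supported in degree at
most $d$.

If $\deg D<2g-2$, then $H^0(T_X(D)|_D)\to H^1(T_X)$ is injective, and its image
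consists of the classes supported on $D$. Since $3d<2g-2$, a class has at most one
expression as a principal part on any given divisor of degree at most $3d$. It
follows that each $\xi\in W_K$ has a unique minimal support $D(\xi)$ of degree at
most $d$. It also follows that $D(\xi+\alpha\xi')=\max(D(\xi),D(\xi'))$ for
general $\alpha\in\overline F$. So we can take $D_K=D(\xi)$, where $\xi$ is chosen
to make the degree maximal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By \ref{common}, $\dim W_K\le d$. So $\dim_K\Omega^1_{K/F}\ge3g-3-d$, and the
inseparable degree of $K/F$ is at least $[K:FK^p]\ge p^{3g-3-d}$. This proves (2).

For (1), note that if $W_K=0$, then $F\subset K^p=k_0^p(t^p)$. This is a ruling of
smaller degree with the same number of conjugates. So we can assume that
$W_K\ne0$, and then $D_K\ne0$. An automorphism of $\overline F/F$ that preserves $K$
also preserves $D_K$. So the number $\nu$ of conjugates of $D_K$ is at most the
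number of conjugates of $K$. The sum of the conjugates of $D_K$ is invariant, so
that its multiple by some power $p^i$ is defined over $F$.

By the Franchetta theorem, proved in all characteristics by Schr\"oer \cite{Sc},
the Picard group of the generic curve of genus $g\ge3$ is generated by its
canonical class. So $2g-2$ divides $p^i\nu\deg D_K$. Since $p>2g-2$, it divides
$\nu\deg D_K$, and so $\nu\ge(2g-2)/d\ge c\log g$.
\end{proof}

Theorem \ref{main1} follows, since a normal extension is its own only conjugate.

\begin{remark}
There are two obstacles to removing the remaining hypotheses. When $p\le2g+1$ the
inertia can be wild, and then Sections \ref{aut} and \ref{rare} do not apply. When
$K$ has many conjugates, the existence of $D_K$ is not in itself contradictory.
Indeed, moving one branch point of a cover of $\PP^1$ gives a curve through a
general point of $M_g$ whose Kodaira--Spencer class is supported on a single point.
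For $g\ge g_0$ and $p>2g+1$, Theorem \ref{support} reduces the non-uniruledness of
$M_g$ to showing that no covering family of \emph{rational} curves has
Kodaira--Spencer classes of such small support.
\end{remark}

\end{document}
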